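\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathrm d}

\begin{document}
\title[Weak localization with Cauchy potential]{Weak localization and antilocalization for the two-dimensional Anderson model with Cauchy potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model with Cauchy potential on $\Z^2$, with $N$ orbitals per vertex and a deterministic nearest neighbor hopping that mixes the orbitals. We follow the conductances of the Brownian interpolation through the length scales $s$. To leading order, their conductivity is $g_0-\frac1\pi\log s$ for real hopping and $g_0+\frac1{2\pi}\log s$ with spin-orbit coupling, as predicted by the scaling theory of localization. We deduce the limit law of the local density of states at exponentially small resolution: it is a geometric Brownian motion at an explicit time. For real hopping this time blows up exactly at the length $e^{\pi g_0}$, and the localization length is at least $e^{(\pi-o(1))g_0}$. With spin-orbit coupling and $N$ large but fixed, the spectrum is purely singular continuous on an interval.
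\end{abstract}
\maketitle

\section*{Introduction}
In \cite{Sabot}, Sabot writes a Cauchy potential as the exit point of complex Brownian motions and follows the conductances $|G(x,y)|^2$ along this interpolation. Their equation resembles that of the $\mathbb H^{2|2}$ model, and he conjectures a comparison between the fractional moments of $\Im G(x,x)$ and their $\mathbb H^{2|2}$ counterparts. The purpose is to read the large scale behavior of the Anderson model off the initial network of conductances. We do this directly in dimension two, where the network is marginally recurrent and interference decides the outcome.

The expected picture is classical. Let $g_0\gg1$ be the bare conductivity. For real hopping, the conductivity at length $s$ should be $g_0-\frac1\pi\log s$ \cite{AALR,GLK}, so that localization sets in at $s\approx e^{\pi g_0}$. With spin-orbit coupling it should be $g_0+\frac1{2\pi}\log s$ per Kramers pair \cite{HLN}. The local density of states should become log-normal along the way \cite{Lerner}.

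On the rigorous side, the preprint \cite{OAI2} gives pure point spectrum at every disorder for the one-orbital model with uniform potential, without an estimate of the localization length. Polynomial lower bounds at weak disorder are in \cite{SSW,Chen}. For Gaussian band matrices of width $W$, where $g_0\asymp W^2$, the localization length exceeds every power of $W$ \cite{DYYY}, and even $\exp(W^{1-\eps})$ \cite{LY}. At all these lengths the logarithmic correction is still small compared with $g_0$.

\subsection*{The model}
An \emph{orbital} is an element $i$ of $\Z^2\times\{1,\dots,N\}$, and $x_i$ is its vertex. The entries of our operators are $\mathsf n\times\mathsf n$ matrices, and we set
$$
\mathsf n=1,\ \varkappa=-2\quad\text{(real hopping)},\qquad \mathsf n=2,\ \varkappa=1\quad\text{(spin-orbit coupling)}.
$$
For such a matrix, $\tr M$ is the normalized trace, $|M|^2=\tr{MM^*}$ and $M^\sharp=2\tr M-M$. Note that $(MM')^\sharp=M'^\sharp M^\sharp$.

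The hopping $H$ is $2\Z^2$-periodic, vanishes for $|x_i-x_j|>1$, has a connected graph and is bounded uniformly in $N$. It is time reversal invariant: $H_{ji}=H_{ij}^*=H_{ij}^\sharp$. Its entries are thus real numbers or quaternions. The potential $V$ consists of i.i.d.\ scalar Cauchy variables of fixed scale $\lambda>0$. We fix an energy $E$ and an orbital $o$, and set
$$
G(\eta)=(H+V-E+\imath\eta)^{-1},\qquad Y(\eta)=-\Im G_{oo}(\eta).
$$
The diagonal entries of $G$ are scalar by time reversal. Up to normalization, $\E\,Y(\eta)^p$ is the quantity $I_A$ of \cite{Sabot}.

We write $a\prec b$ for $|a|\le(\log N)^Cb$. We say that $H$ is \emph{mixing} if the averaged resolvent $G^0=(H-E+\imath\lambda)^{-1}$ has the following properties. Here $\mathsf m\in\mathbb C$ and $J:\Z^2\to\mathbb R_+$ do not depend on $N$, and $J$ has the symmetries of the square and is positive on unit vectors.
\begin{itemize}
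\item[(M1)] $G^0_{ij}-\mathsf m\delta_{ij}\prec N^{-1/2}$.
\item[(M2)] $\sum_{j\ne i,\,x_j=y}G^0_{ij}(G^0_{ij})^*-J(y-x_i)\prec N^{-1/2}$ for all $i,y$.
\item[(M3)] The operator $f\mapsto\big(\sum_{j\ne i}[G^0_{ij}f_j(G^0_{ij})^*-N^{-1}J(x_j-x_i)\tr{f_j}]\big)_i$ has norm $\prec N^{-1/4}$ on matrix valued $\ell^2$.
\end{itemize}
Appendix~\ref{appB} gives explicit hoppings, in both classes, that are mixing for all $E$ and $\lambda$. The conditions are stable under perturbations of norm $1/N$. The bare conductivity is
$$g_0=2\lambda^2N\sum_xx_1^2J(x).$$

\subsection*{What we prove: the local density of states}
Let $Y_*=-\Im(V_o-\imath\lambda+1/\mathsf m)^{-1}>0$, and let $B$ be an independent standard Brownian motion.

\begin{theorem}\label{thm1}
Let $H$ be mixing, $t>0$ and $\eta=\exp(-4\pi g_0t)$. If $1+\varkappa t>0$, then as $N\to\infty$,
$$
Y(\eta)\longrightarrow Y_*\,e^{B(\tau)-\tau/2}\quad\text{in law},\qquad \tau=\varkappa\log(1+\varkappa t).
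$$
Otherwise $Y(\eta)\to0$ in probability. In particular, for real hopping and $0<p<1$,
$$\E\,Y(\eta)^p\longrightarrow(1-2t)_+^{\,p(1-p)}\;\E\,Y_*^p .$$
\end{theorem}

For real hopping the local spectrum thus changes from continuous to singular at the resolution $\eta=e^{-(2\pi+o(1))g_0}$. This is the level spacing of a box of side $e^{(\pi+o(1))g_0}$.

\begin{corollary}\label{cor}
Let $H$ be real and mixing. If $\E|G_{oj}(\eta)|^{1/2}\le e^{CN}e^{-|x_j-x_o|/\xi}$ for all $j$ and $\eta>0$, then $\xi\ge e^{(\pi-o(1))g_0}$.
\end{corollary}

With spin-orbit coupling the flow can be followed forever at fixed $N$.

\begin{theorem}\label{thm2}
Let $\mathsf n=2$ and let $H$ be mixing, uniformly for $E$ in a compact interval $I$. For every sufficiently large $N$, the spectrum of $H+V$ in $I$ is almost surely purely singular continuous.
\end{theorem}

The interval lies in the spectrum, since $V_o$ has full support. We know of no earlier example of singular continuous spectrum for a periodic finite range hopping with an i.i.d.\ absolutely continuous potential. Both theorems rest on the scaling law for the conductivity, Theorem~\ref{thm3} below.

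\subsection*{The interpolation as a renormalization flow}
We run the Brownian motions of \cite{Sabot} one at a time and leave fewer and fewer of them unfinished. Finishing one replaces the Laplacian of the network by a Schur complement plus a centered noise. We control this noise as a matrix martingale in random order, an idea due to Kyng and Sachdeva \cite{KS}.

Several ingredients have close relatives in the proof of delocalization for $d\ge3$ in \cite{OAI1}: trading damping for randomness, the Laplacian given by the Ward identity, fourth moments of rows, and the treatment of bad regions through a scattering matrix. The probabilistic induction is that of multiscale analysis \cite{vDK}.

In dimension two no power is gained from one scale to the next, so the second order effect of the noise must be computed exactly. We do this by adding three explicit correctors to the Dirichlet energy, which turn it into an approximate martingale.

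\subsection*{Organisation of the paper}
Section~\ref{s1} studies the interpolation. Section~\ref{s2} defines the renormalization and states the scaling law, which is proved in Sections~\ref{s3} and~\ref{s4}. Section~\ref{s5} proves the results above and Section~\ref{s6} discusses them. Appendix~\ref{appA} deals with bad regions.

Below, ``w.o.p.''\ means with probability $1-O(N^{-A})$ for every $A$.

\section{The interpolation and its network of conductances}\label{s1}
\subsection{Definitions and elementary moves}
Consider a box or a torus, a complex potential $V$ with $X_k=\Im V_k\ge0$, and $G=(H-E+V)^{-1}$. The orbital $k$ is \emph{open} if $X_k>0$. By the Ward identity, the matrix
$$S=1-2\imath\sqrt X\,G\sqrt X$$
on the open orbitals is unitary, and $S_{ji}=S_{ij}^\sharp$. We set $r_k=S_{kk}$, which is scalar, $T_k=1-|r_k|^2$ and $W_{ij}=|S_{ij}|^2$. The matrix $W$ is symmetric and stochastic. Off the diagonal it is twice the matrix $\tilde W$ of \cite{Sabot}.

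A \emph{move} at $k$ replaces $V_k$ by $\Re V_k+\imath X_k\frac{1+z}{1-z}$, where $z$ has a rotation invariant law on the closed unit disc. This is Brownian motion stopped on a hyperbolic circle. When $|z|=1$ we say that $k$ is \emph{closed}. With $u=z/(1-r_kz)$, the resolvent identity gives
\begin{equation}\label{move}
G'=G-2\imath uX_kG_{\cdot k}G_{k\cdot},\qquad S'_{ij}=S_{ij}+uS_{ik}S_{kj}\quad(i,j\ne k).
\end{equation}
The off-diagonal part of row $k$ is multiplied by a scalar of modulus $\sqrt{1-|z|^2}/|1-r_kz|$, and $|r'_k|=|r_k-\bar z|/|1-r_kz|$. We have $\E u=\E u^2=0$, and $\E|u|^2=1/T_k$ for a closing.

Bounded functions of $V$ that are harmonic in each coordinate are martingales under moves. Hence, if we start from $V=\imath\lambda$ and eventually close every orbital, by any adapted rule, the final potential is i.i.d.\ Cauchy. Since $\imath G$ has nonnegative real part, $\Re(v,\imath Gv)$ and $\Re(v,\imath Gv)^{1/2}$ are nonnegative supermartingales. By polarization, at every stage,
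\begin{equation}\label{apriori}
\E(-\Im G_{ii})\le1/\lambda,\qquad \E|G_{ij}|^{1/2}\le C.
\end{equation}
The same argument bounds the half moments of $(1-SZ)^{-1}$, where $Z=\operatorname{diag}(z_k)$.

A \emph{field} $f=(f_i)$ is a family of Hermitian $\mathsf n\times\mathsf n$ matrices, and $(f',f)=\sum_i\tr{f'_if_i}$. A \emph{constant} is a constant scalar field. For operators we write $\|S\|_{HS}^2=\sum|S_{ij}|^2$. Let
$$(\Phi f)_i=\sum_jS_{ij}f_jS_{ij}^*,\qquad L=1-\Phi,$$
and let $\Phi^\circ$ be $\Phi$ without the term $j=i$. Then $\Phi$ is a contraction of $\ell^2$, $L^*f=(Lf^\sharp)^\sharp$ and $(f,Lf)=\frac12\|[S,f]\|_{HS}^2$. Both $L$ and $L^*$ vanish on constants. The scalar block of $L$ is the Laplacian $1-W$.

When $k$ is closed, \eqref{move} gives
\begin{equation}\label{schur}
L'=L-L_{\cdot k}T_k^{-1}L_{k\cdot}+\mathcal A_k,\qquad\E\mathcal A_k=0.
\end{equation}
If $T_k\ge c$, then
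\begin{equation}\label{noise}
|(f',\mathcal A_kf)|\le C\,\mathsf e_k(f)\mathsf e_k(f'),\qquad \mathsf e_k(f)^2=\min_{c\in\mathbb R}\sum_{j\ne k}W_{kj}|f_j-c|^2 .
\end{equation}
Indeed, $\mathcal A_k$ and its adjoint vanish on constants, and each term of $(f',\mathcal A_kf)$ is a trace of $f'S_{\cdot k}$ and $S_{k\cdot}f$ against a bounded matrix.

Finally, let $h$ be a scalar field and $b=ShS^*-h$. Substituting \eqref{move} shows that a closing transforms $b$ into
\begin{equation}\label{transport}
b'_{ij}=b_{ij}+uS_{ik}b_{kj}+\bar u\,b_{ik}S_{jk}^*+|u|^2S_{ik}b_{kk}S_{jk}^*,\qquad b_{kk}=-(Lh)_k .
\end{equation}

\subsection{Closing orbitals in random order}
\begin{theoA}[\cite{Tropp}]\label{freedman}
A martingale of matrices of size at most $d\times d$, started at $0$, with increments of norm at most $\beta$, and with both predictable quadratic variations of norm at most $v$, reaches norm $x$ with probability at most $2d\exp(-x^2/(2v+2\beta x/3))$.
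\end{theoA}

We close at most $N^C$ orbitals in uniform random order. When $m$ of them remain, each is chosen with probability $1/m$, and $\sum1/m\prec1$. So if the possible increments of a martingale are bounded by $\beta$, and their squares summed over the choices of $k$ are bounded by $\beta^2$, the martingale is $\prec\beta$ w.o.p. We write $\pi$ for the indicator of the orbitals still to be closed.

Let $U^*\subset A$ be sets of open orbitals. Fields are supported in $A$, and $L$, $\Phi^\circ$ are compressed to $A$. Let $\Pi\ge0$ be a form of norm at most $N^{-10}$ on scalar fields on $U^*$; it only serves to remove the zero mode. Set $\cM=L(0)+\Pi$ and $\|f\|_+^2=(f,\cM f)$, where $(0)$ denotes initial values. Let $\|\cdot\|_-$ be the dual norm. We assume
\begin{equation}\label{nash}
\|\mu\|_-\le C\|\mu\|_2+C\sqrt{\log N/N}\,\|\mu\|_1,\qquad \|f-\tr f\|_2\le C\|f\|_+ .
\end{equation}
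A subset of $A$ is \emph{smoothing} if $\|\Phi^\circ\mu\|_2\prec N^{-1/5}\|\mu\|_2+N^{-1/2}\|\mu\|_1$ for all $\mu$ supported in it. For any open $i$, let $\rho^i=(W_{ij})_{j\in A\setminus\{i\}}$.

\begin{lemma}\label{dilution}
Assume \eqref{nash}, and that initially $T_i\ge c$ and $W_{ij}\le w$ for $i\in A$, $j\ne i$, where $N^{-1}\le w\le N^{-0.9}$. Close $A\setminus U^*$ in random order. W.o.p., at all times:
\begin{itemize}
\item[(i)] $|S_{ij}-S_{ij}(0)|^2\prec w$ for $i\in A$. Moreover $L+\Pi$ is the Schur complement of $\cM+\cN$, where $(f',\cN f)\prec\sqrt w\|f\|_+\|f'\|_+$.
\item[(ii)] A smoothing set remains smoothing.
\item[(iii)] If $A$ is smoothing, then $\|\rho^i1_{A'}\|_2\prec\|\rho^i(0)1_{A'}\|_2+N^{-1/2}$ for all $A'\subset A$, and
$$|S_{ij}-S_{ij}(0)|^2\prec(\|\rho^i(0)\|_2+N^{-1/2})(\|\rho^j(0)\|_2+N^{-1/2}).$$
\item[(iv)] Let $A$ contain all open orbitals. Let $h$ be a given scalar field with $\cM h=\mu+e$, where $\mu$ is supported in $U^*$. Then every entry of $ShS^*$ changes by $\prec\sqrt w\,(\|h\|_\infty+\|e\|_-+\sqrt w\|h\|_+)$.
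\end{itemize}
\end{lemma}

\begin{proof}
Let $\cN$ be the sum of the past $\mathcal A_k$. The Schur complement identity follows from \eqref{schur}. Stop when some $|S_{ij}-S_{ij}(0)|^2$ with $i\in A$ exceeds $(\log N)^{C_1}w$, or when the norm of $\cN$ relative to $\|\cdot\|_+$ exceeds $N^{-1/3}$. Until then $u$ is bounded.

Since $\Phi$ is a contraction, $\|Lf\|_2^2$ and $\|L^*f\|_2^2$ are at most $2(f,Lf)$. With \eqref{nash}, this shows that $\cM+\cN$ is bounded and coercive for $\|\cdot\|_+$. Suppose $(\cM+\cN)h=\mu+e$, with $\mu$ supported on open orbitals. We can cancel $e$ on the closed orbitals by subtracting from $h$ a field supported there, of norm at most $2\|e\|_-$. Hence
\begin{equation}\label{stab}
\begin{gathered}
\|(L+\Pi)h-\mu\|_2\le C\|e\|_-,\\
(h',(L+\Pi)h)=(h',(\cM+\cN)h)+O(\|e\|_-\|e'\|_-),
\end{gathered}
\end{equation}
where $e'$ is associated with $h'$ and the adjoint. In particular $(f,Lf)\le C\|f\|_+^2$. Taking $c=\tr{f_k}$ in \eqref{noise}, we get $\sum_k\mathsf e_k(f)^2\le C\|f\|_+^2$. Applying \eqref{nash} to $\mu_j=W_{kj}f_j$, we get $\mathsf e_k(f)^2\prec w\|f\|_+^2$. So \eqref{noise} and Theorem~\ref{freedman} give the bound on $\cN$.

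Next, apply \eqref{stab} to a field $h$ on the open orbitals, with $e=\cN h-\Phi^\circ(0)h$. This gives
\begin{equation}\label{smooth}
\|\Phi^\circ h\|_2\le C\|\Phi^\circ(0)h\|_2+N^{-1/4}\|h\|_2+C\sqrt{\log N/N}\,\|h\|_1,
\end{equation}
which proves (ii). Note that $\|\Phi^\circ(0)h\|_2\le C\sqrt w\|h\|_1$ in all cases.

Let $Q_j$ be the sum of the products $W_{ik}W_{kj}$, each taken when $k$ is closed. By \eqref{move}, Azuma's inequality and a dyadic decomposition of $Q_j$,
$$\rho^i_j\le2\rho^i_j(0)+(\log N)^2Q_j+e^{-N}.$$
Each step of the compensator of $Q$ is $1/m$ times the scalar part of $\Phi^\circ\pi\rho^i$. The martingale part of $Q$ is $\prec w$ in $\ell^2$. Since $\|\rho^i\|_1\le1$ and $\|\rho^i\|_2\le N^{-0.4}$, \eqref{smooth} yields $\|Q\|_2\prec\sqrt w$, with an exponent independent of $C_1$. It yields $\|Q\|_2\prec N^{-1/2}$ if $A$ is smoothing. The squared increments of $S_{ij}$ sum to at most $C\|\rho^i\|_2\|\rho^j\|_2$. This proves (iii), and shows that for $C_1$ large we do not stop.

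For (iv) we use \eqref{transport}. The squared martingale increments sum to $\prec w\|h\|_\infty^2$. By Cauchy--Schwarz, the last terms sum in absolute value to $\prec\sqrt w\|\pi Lh\|_2$, which is bounded by \eqref{stab}.
\end{proof}

\section{The renormalization flow}\label{s2}
\subsection{Scales and reference network}
Fix a small absolute constant $\eps$, then $K\ge100$, then $K'$ large, then $K''$ larger still. A quantity is \emph{negligible} if it is $O(N^{-A})$, where $A$ can be made as large as we wish through $K''$. Let $s_0=1$ and
$$
\bar g_n=g_0+\frac{\varkappa}{2\pi}\log s_n,\qquad \Lambda_n=N_n^K,\qquad s_{n+1}=\Lambda_ns_n,
$$
where $N_n$ is the largest power of $4$ not exceeding $\max(N,\bar g_n)$. We fix $\delta>0$ and consider only levels $n$ with $\bar g_n\ge\delta g_0$. Then $\bar g_n\asymp N_n$ and $\log s_n\le CN_n$. At level $n$ we write $N,\Lambda$ for $N_n,\Lambda_n$, also in the notation $\prec$, and we measure distances in units of $s_n$.

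At level $n\ge1$ there will be at most one open orbital for each point of $\Z^2$, and a \emph{cell} is a square of side $\ell=\sqrt N$. At level $0$ a cell is a vertex and $\ell=1$. For a union of cells $A$ let
$$\cD_A(f)=\sum_{\mathcal C\sim\mathcal C'}\ \min_{c\in\mathbb R}\sum_{i\in\mathcal C\cup\mathcal C'}|f_i-c|^2,$$
the sum being over adjacent cells of $A$.

Let $\sigma$ be a $2\times2$ tensor close to $g\,\mathrm{Id}$, where $g=\sqrt{\det\sigma}\asymp N$. Let $\Delta_\sigma$ generate the walk with rates $\frac18\operatorname{tr}\sigma\pm\frac12\sigma_{12}$ in the directions $(1,\pm1)$, $(-1,\mp1)$, and $\sigma_{\nu\nu}-\frac14\operatorname{tr}\sigma$ in the directions $\pm e_\nu$. It discretizes $\nabla\cdot\sigma\nabla$. On a torus of side $N^C$, let $\Gamma=(-\Delta_\sigma)^{-1}$ be its mean zero Green function. For a subset $U$ let
$$W^0_U=(1_U-\Delta_\sigma)^{-1}\big|_{U\times U},\qquad L^0_U=1-W^0_U.$$
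We omit $U$ when it is the whole lattice. The kernels $W_U^0$ and $\Gamma$ act on the scalar part of a field.

We use the following standard facts on random walks (see \cite{LL}).
\begin{itemize}
\item $L^0_U$ is the Schur complement of $L^0$. Its inverse on neutral charges is $1+\Gamma|_{U\times U}$.
\item $W^0\ge c/N$ between adjacent cells, $W^0$ decays exponentially on the scale $\ell$, and $L^0\asymp\cD$.
\item The entries of $\Gamma$ are $\prec1/N$, and so are those of $W^0_U$ if $|U|\ge N$.
\item $\Gamma(x)$ differs from the Green function of $-\nabla\cdot\sigma\nabla$ on the continuous torus by $\prec N^{-1}|x|^{-2}$. Near the origin the latter is $c_0+\gamma(x)+O(|x|^2/\mathrm{side}^2)$, where $c_0\prec1/N$ and
\begin{equation}\label{gamma}
\gamma(x)=-\frac1{4\pi g}\log(x\cdot g\sigma^{-1}x).
\end{equation}
\end{itemize}
We set $\gamma(0)=0$. The next lemma converts operator norms into energy norms.

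\begin{lemma}\label{local}
Let $A$ be the torus or the complement of a large square. Let $\mathcal B$ be a bilinear form on fields on $A$, of range $\ell N^{2\eps}$, symmetric on scalar fields, and vanishing when one argument is constant. Then
$$|\mathcal B(f',f)|\le N^{C\eps}\sum_Q\|\mathcal B\|_Q\,\cD_{Q\cap A}(f)^{1/2}\cD_{Q\cap A}(f')^{1/2},$$
where the squares $Q$ have side $9\ell N^{2\eps}$ and bounded overlap, and $\|\mathcal B\|_Q$ is the $\ell^2$ norm of the restriction to $Q$.
\end{lemma}
\begin{proof}
Tile $A$ by squares of side $\ell N^{2\eps}$, with indicators $\chi_a$. Write $f=\sum c_a\chi_a+f_1$, where $c_a$ is the scalar mean on a tile, and similarly for $f'$. In the terms containing $f_1$ or $f_1'$, subtract a local constant from the other argument. The remaining term equals $-\frac12\sum(c_a-c_b)(c'_a-c'_b)\mathcal B(\chi_a,\chi_b)$. Conclude by the Poincar\'e inequality on connected sets of $N^{C\eps}$ cells.
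\end{proof}

\subsection{Construction}
We start from $V^{(0)}=\imath\lambda$ and $\sigma_0=g_0\mathrm{Id}$. At level $0$ all points are declared good.

Let $n\ge1$ and $R=N^5$. For a point $i$, compute $S$ from the restriction of $H-E+V^{(n)}$ to the square of radius $3R$ around $i$. Set
$$
\sigma_n(i)=\frac12\sum_{|j-i|\le N}W_{ij}\,(j-i)^{\otimes2},\qquad\sigma_n=\E\,\sigma_n(i),\qquad g_n=\sqrt{\det\sigma_n},
$$
with $\sigma_n(i)=0$ if $i$ carries no open orbital. The tensor $\sigma_n$ is the conductivity at length $s_n$, and we use it in the reference network. For a unit vector $\xi$ let
$$a_{ij}=\sum_lS_{il}\;\xi\cdot(l-i)\;S_{jl}^*.$$
The point $i$ is \emph{good} if the following hold.
\begin{itemize}
\item[(G0)] Every point of the square carries an open orbital, and the resolvent of the square has norm at most $e^{N^2}$. Every solution of $(H-E+V^{(n)})\psi=0$ in the square of radius $R$ is bounded, in the square of radius $2N$, by $e^{-N^3}$ times its maximum (outer boundary included).
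\item[(G1)] $\sum_jW_{ij}^2\le N^{-1+\eps}$, and $W_{ij}\le\min\{N^{-1+2\eps},(\ell N^\eps/|i-j|)^{K''}\}$ for all $j$.
\item[(G2)] $\Phi-W^0$, compressed to the square of radius $N$, has norm at most $N^{-0.45}$.
\item[(G3)] $|((\Phi-W^0)1_Q)_i|\le N^{-0.4}$ for all rectangles $Q$, and $|a_{ij}|\le\ell N^{-0.4}$ for all $j,\xi$.
\end{itemize}
Consider a larger volume whose resolvent has norm at most $e^{N^2}$. By (G0), its rows near a good point agree with the local ones, and vanish beyond distance $R$, up to $e^{-N^3/2}$. At level $0$ this follows from the Combes--Thomas estimate.

To pass to level $n+1$, choose a uniform random coset of $\Lambda\Z^2$. Around each of its points take $N^2$ \emph{candidates} in a fixed pattern, at mutual distances at least $N^{11}$ and within distance $N^{13}$ of the point. At level $0$ we take the first orbital of each such vertex. A candidate is \emph{eligible} if all points within distance $N^{10}$ of it are good.

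Each eligible candidate $k$ makes a move with $z$ uniform in a disc. The radius is $2N^{-1/2+\eps}$ if $n\ge1$, and $\frac12(1+|1-2\imath\lambda\mathsf m|)<1$ if $n=0$. In each pattern we keep the first eligible candidate with $|\bar z-r_k|\le N^{-1/2}$, where $r_k$ is computed locally. This resets its reflection coefficient to $O(N^{-1/2})$. All other orbitals are closed, which defines $V^{(n+1)}$.

Each move uses its own independent random variable. Given the cosets, the construction at level $n\ge1$ is stationary on $\Z^2$, and the above local quantities have range of dependence at most $10R$. Every orbital is almost surely closed at some level.

\subsection{Main theorem about the flow}
\begin{theorem}\label{thm3}
Let $H$ be mixing and $N$ large. For all $n\ge1$ with $\bar g_n\ge\delta g_0$, a point is bad with probability at most $N_n^{-K'}$, and
$$g_n=g_0+\frac{\varkappa}{2\pi}\log s_n+O(N_n^{4/5}),\qquad\sigma_n/g_n=\mathrm{Id}+O(N_0^{-1/5}).$$
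\end{theorem}

The proof uses two lemmas. In both, we assume that the conclusions of the theorem hold at level $n$, or that $n=0$.

\begin{lemma}\label{step}
The probability bound holds at level $n+1$, and $\sigma_{n+1}-\sigma_n=O(N^{0.55})$.
\end{lemma}

\begin{lemma}\label{gain}
For $n\ge1$ there are tensors $\hat\sigma_n=\sigma_n+O(N^{1/5})$, defined from level $n$ alone, such that
$$\hat\sigma_{n+1}=\hat\sigma_n+\frac{\varkappa\log\Lambda}{2\pi g_n}\,\sigma_n+O(N^{-1/4}).$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $\hat g_n=\sqrt{\det\hat\sigma_n}$. By Lemma~\ref{gain}, $\hat g_n-\bar g_n$ changes by $O(N_n^{-1/4})$ in one step, and $\hat\sigma_n/\hat g_n$ by $O(N_n^{-5/4})$. Each value of $N_n$ occurs at most $CN_n$ times. Summing, and using Lemma~\ref{step} for the first step, closes the induction with a power of $N$ to spare.
\end{proof}

\section{One step of the flow: proof of Lemma~\ref{step}}\label{s3}
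\subsection{Preparation}
We run the construction on the torus $\T$ of side $N^{20}\Lambda$, which does not change the law of local quantities. Outside an event of probability $2|\T|^2N^{-2K'}$, the following hold.
\begin{itemize}
\item All bad points lie in one square of side $20R$, by independence.
\item The resolvents that we use have norm at most $e^{N^2}$, by \eqref{apriori}.
\item Every pattern has a kept candidate, since each eligible candidate succeeds with probability at least $c/N$.
\item If $n\ge1$, the averages of $\sigma_n(i)$ over squares of side $N^{20}$ are within $1$ of $\sigma_n$, by Hoeffding's inequality.
\end{itemize}
Let $U'$ be the set of kept orbitals, $w=N^{-1+3\eps}$ and $\theta=N^{-0.44}$. The following lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{heal}
There is a square $Q_0$ of side at most $N^6$ containing the bad points, empty if there is none, with the following property. Move the candidates, close $Q_0$, and let $A$ be its complement. W.o.p.:
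\begin{itemize}
\item[(a)] the closing changes the rows at distance at least $N^6$ from $Q_0$ by at most $e^{-N}$;
\item[(b)] $T_i\ge c$, $W_{ij}\le w$ for $i\ne j$, and $A$ is smoothing;
\item[(c)] $(f,Lf)\ge c\,\cD_A(f)$.
\end{itemize}
\end{lemma}

Let $\Pi(f)$ be $N$ times the square of the mean of $\tr f$ over $U'$. By reflection, a field on $A$ extends to $\T$ with comparable energy $\cD$. Effective resistances between cells are $O(\log N/N)$, so (c) implies \eqref{nash}. We can therefore apply Lemma~\ref{dilution} to the closing of $A\setminus U'$.

Initially the kept rows satisfy $\|\rho^i\|_2^2\le CN^{-1+\eps}$ and $|r_i|\le CN^{-1/2}$, and their mutual entries are negligible. By (iii), at the end $\sum_jW_{ij}^2\prec1/N$ and $W_{ij}\prec N^{-1+\eps}$. This is (G1) except for the decay.

\subsection{Approximately harmonic fields}
Let $f$ be a field on $U'$ with $(f,L^0_{U'}f)=1$. Let $\phi$ solve $(1_{U'}-\Delta_\sigma)\phi=1_{U'}\tr f$, and set $\mu=(f-\phi)1_{U'}$. Then $\|\mu\|_2^2+(\phi,-\Delta_\sigma\phi)=1$.

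Let $\tilde\phi$ be a smooth symmetric mollification of $\phi$ at scale $N^{40}$. Using cutoffs, modify $\tilde\phi$ into a function $\bar\phi$ that is constant within distance $N^7$ of $Q_0$ and of each moved candidate. By the estimates on $\Gamma$, the energy of $\phi-\tilde\phi$, its supremum and its $\ell^2(U')$ norm are all $\prec1/N$. The energy of $\tilde\phi-\bar\phi$ is at most $N^{-50}$.

Set $\bar\mu=(f-\bar\phi)1_{U'}$ and $h=\bar\phi+\bar\mu$. We claim that
\begin{equation}\label{harm}
L(0)h=\bar\mu+e,\qquad e=L(0)\bar\phi-\Phi(0)\bar\mu,\qquad\|e\|_-\le\theta .
\end{equation}
Test $e$ against a field $f'$, extended to $\T$. The links on which $\bar\phi$ varies belong to unchanged good rows. By Lemma~\ref{local}, (G1) and (G2), replacing $L(0)\bar\phi$ by $L^0\bar\phi$ costs $N^{-0.45+C\eps}\|f'\|_+$. At level $0$ we use (M2) instead, since $\bar\phi$ is constant on cells. By Taylor expansion we may then use $-\Delta_\sigma\tilde\phi$, which is the mollification of $\tr\mu$.

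What remains is the sum over $k\in U'$ of $\mu_k$ times the difference of two averages of $f'$ around $k$. Both averages have weights at most $w$. So the squared difference is $\prec w$ times the energy of $f'$ within distance $N^{41}$ of $k$. This proves \eqref{harm}. The same holds for the adjoint.

Now let $h'$ be constructed from a second normalized field $f'$ on $U'$. By Taylor expansion and the bound on the averages of $\sigma_n(i)$, or by (M2) at level $0$,
$$(h',L(0)h)=(\mu',\mu)+(\phi',-\Delta_\sigma\phi)+O(N^{-1/2+C\eps}).$$
The main term is $(f',L^0_{U'}f)$. By \eqref{stab}, for fields of mean zero, the final operator satisfies
\begin{equation}\label{out}
(f',Lf)=(f',L^0_{U'}f)+O(N^{-1/2+C\eps}).
\end{equation}

The continuous Green function is scale invariant. Hence, on neutral charges, $\Gamma|_{U'\times U'}$ differs in norm by $\prec1/N$ from the Green function of the new lattice. So the same holds for $W^0_{U'}$ and the kernel $W^0$ of the new lattice. Testing \eqref{out} on the lowest Fourier modes, and using the decay proved below, gives $\sigma_{n+1}-\sigma_n=O(N^{1/2+C\eps})$. Changing $\sigma_n$ into $\sigma_{n+1}$ thus changes $W^0$ by $N^{-1/2+C\eps}$ in norm, and its rows by $N^{-1+C\eps}$ in $\ell^2$. This proves (G2).

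\subsection{Entries and polynomial decay}
Let $\ell_*=\Lambda\sqrt N$. Let $f$ be scalar, bounded by $1$ and supported in a square of side $\ell_*N^{3\eps}$. Its energy is at most $N^{1+C\eps}$. By \eqref{harm} and Lemma~\ref{dilution}(iv), at all times,
\begin{equation}\label{row}
|(ShS^*)_{ij}-(ShS^*)_{ij}(0)|\le N^{C\eps}\theta .
\end{equation}
For $i,j\in U'$ the initial value is $\delta_{ij}(W^0_{U'}f)_i+O(N^{-1/2+C\eps})$. Take for $f$ the indicator of a rectangle, and then a linear function restricted to a square. Linear functions are harmonic for the reference network, so this gives (G3), once the decay in (G1) justifies the truncations.

To prove the decay, let $d_0=\ell_*N^{\eps/4}$ and $\beta=N^{-\eps/8}$. Apply \eqref{row} to the indicator of the square of radius $d_0/2$ around $k$. It shows that $\sum_{|j-k|>d_0}W_{kj}\le N^{-1/3}$ for all $k$, at all times. We stop if this fails.

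Let $\Theta=\sum W_{ij}|i-j|^{K''}$. Closing $k$ removes its row and column, and adds in mean $P_{ij}=|S_{ik}S_{kj}|^2/T_k$ to $W_{ij}$. The marginals of $P$ are $W_{k\cdot}$, and $P_{ij}\le CW_{ki}W_{kj}$. With $d_i=|i-k|$,
\begin{multline*}
|i-j|^{K''}\le(1+\beta)^{K''}(d_i^{K''}+d_j^{K''})+(2d_0/\beta)^{K''}\\
+2^{K''}(d_i^{K''}1_{d_j>d_0}+d_j^{K''}1_{d_i>d_0}).
\end{multline*}
So the mean increments of $\Theta$, summed over $k$, are at most $C\beta\Theta+N|\T|(2d_0/\beta)^{K''}$. The initial links are shorter than $N^7$, up to $e^{-N}$. Hence $\E\Theta\le N^2|\T|(2d_0/\beta)^{K''}$ at the end. Markov's inequality gives the decay in (G1) outside an event of negligible probability. The same proof applies if two more orbitals of $A$ are left open.

\subsection{Decay of solutions}
Here distances are in units of $s_{n+1}$, and $G,S,X$ refer to $V^{(n)}$. Write $V^{(n+1)}$ as the result of one move $z_k$ at each open orbital. Suppose $(H-E+V^{(n+1)})\psi=\omega$. Then $b=\sqrt X(1-Z)^{-1}\psi$ satisfies
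\begin{equation}\label{wave}
\psi=G\omega-2\imath G\sqrt XZb,\qquad(1-SZ)b=\sqrt XG\omega .
\end{equation}
For distinct $k,j\in A$, \eqref{move} bounds the entry $(1-SZ)^{-1}_{kj}$ by a constant times the scattering amplitude obtained when $k$ and $j$ are left open. It is therefore negligible if $|k-j|\ge N/4$.

Let $\psi$ be a local solution of the homogeneous equation, and let $x$ be at distance at least $10N$ from $Q_0$. Apply \eqref{wave} to $\psi$ cut off to the square of radius $N$ around $x$, so that $\omega$ lives on the boundary of this square. The vector $\sqrt XG\omega$ is bounded everywhere by $N|\T|\max|b|$. It is bounded by $e^{-N^3/3}\max|\psi|$ at distance at least $1$ from the boundary. Hence, at $x$,
$$|b|\le\tfrac14\max|b|+e^{-N^3/4}\max|\psi|,\qquad|\psi|\le e^{2N^2}\max|b|+e^{-N^3/4}\max|\psi|.$$
Thus $\Xi=|b|+e^{-3N^2}|\psi|$ at $x$ is at most half its maximum within distance $N+1$.

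By the equation, $|b|$ is at most $e^{N^2}$ times the nearby values of $|\psi|$, because $X_k^{\pm1}$ and $|V^{(n)}_k|$ are at most $C^{n+1}$ on open orbitals. Near $Q_0$, we bound $\Xi$ by $e^{CN^2}$ times its maximum on the square contour of radius $N^4$, using the resolvent at level $n+1$. Returning from this contour to $Q_0$ takes $cN^3$ halvings, which more than compensate this loss. Iterating over the distance $N_{n+1}^5$ gives a factor $e^{-cN^4}$, which proves (G0).

The other properties then transfer from the torus to the local squares. For $K'$ large, the total failure probability is at most $N_{n+1}^{-K'}$. This proves Lemma~\ref{step}.\qed

\section{The logarithmic correction: proof of Lemma~\ref{gain}}\label{s4}
\subsection{Estimates at intermediate times}
All quantities in this section are bounded by a power of $N$ that depends only on $K$. For $K'$ large, we may thus assume that $\T$ has no bad point when we compute expectations. Since $n\ge1$, the moves of the candidates change $S$ by $O(N^{-1/2+\eps})$ in norm, up to phases. So (G1)--(G3) persist up to constant factors.

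Let $U$ be the open set after a given number of closings. W.o.p.\ it has $\asymp N$ points in each square of side $\ell_*=(N|\T|/|U|)^{1/2}$. We condition on $U$ and repeat Section~\ref{s3} with $U^*=U$, taking for $h$ the exact $L^0$-harmonic extension of $f$. Now \eqref{harm} follows directly from Lemma~\ref{local}, and the initial values needed in \eqref{row} are given by (G3). We obtain that $W_{ij}\prec w$, that links longer than $\ell_*N^{2\eps}$ are negligible, that $|a_{ij}|\le C\ell_*N^{-0.4}$, and that
\begin{equation}\label{close}
|(f',(L-L^0_U)f)|\le\theta\,(f,L^0_Uf)^{1/2}(f',L^0_Uf')^{1/2}.
\end{equation}

From now on $W^0$ and $L^0$ stand for $W^0_U$ and $L^0_U$. Up to negligible errors we may treat $x_i=\xi\cdot i$ as single valued, so that $a=SxS^*-x$ obeys \eqref{transport}. Let $\alpha=(a_{ii})=-Lx$, $\cE=(x,Lx)$ and $\cV=N|\T|$. Applying \eqref{close} to $x$, after a smooth partition of the torus into boundedly many pieces, we get
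\begin{equation}\label{sizes}
\begin{gathered}
\|a\|_{HS}^2=2\cE\le C\cV,\qquad(\alpha,(1+\Gamma)\alpha)\le C\theta^2\cV,\\
|U|\max|a_{ij}|^2\le CN^{-0.8}\cV .
\end{gathered}
\end{equation}
We also use that $L^0\Gamma=W^0+O(N^{-30})$ entrywise on $U$.

For a functional $F$, let $\dd F$ be its mean change when $k$ is closed, summed over $k\in U\setminus U'$. We write $\simeq$ for equality up to $O(N^{-1.3}\cV)$. At this precision the factors $1/T_k$ can be dropped. Terms with coinciding indices can be added or removed, since they contain an extra diagonal entry of $S$ or $a$.

\subsection{The three correctors}
By \eqref{schur}, $\dd\cE\simeq-(\alpha^\sharp,\pi\alpha)$. Define
$$M_{ik}=S_{ik}a_{ki}1_{i\ne k},\qquad m_{ik}=2\tr{M_{ik}},\qquad q(P,P')=-2\tr{P^\sharp P'^*}.$$
Let $m_k=(m_{ik})_i$ and $q_{ik}=q(M_{ik},M_{ik})$. Since $\tr{P^\sharp}=\tr P$, we have $q_{ik}=q_{ki}$. The correctors are
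\begin{gather*}
F_1=(\alpha^\sharp,(1+\Gamma)\alpha),\qquad F_2=\frac12\sum_{i,k}q_{ik}-\frac12\sum_k(m_k,\Gamma m_k),\\
F_3=\frac12\sum_{i,k}(\Gamma-W^0)_{ik}|a_{ik}|^2 .
\end{gather*}
We will show that
\begin{equation}\label{mart}
\dd\hat\cE\simeq0,\qquad\text{where }\hat\cE=\cE-F_1+F_2+\varkappa F_3 .
\end{equation}

\emph{The first corrector.} Closing $k$ changes $\alpha_i$ by $-L_{ik}\alpha_k$ in mean, with leading fluctuation $uM_{ik}+\bar uM_{ik}^*$. In $\dd F_1$, the mean change contributes
$$-2(\alpha^\sharp,(1+\Gamma)L\pi\alpha)+(\alpha^\sharp,\pi\alpha)\simeq-(\alpha^\sharp,\pi\alpha),$$
with error $C\theta^3\cV$ by \eqref{close}. Adding the contribution of the fluctuation,
\begin{equation}\label{d1}
\dd(\cE-F_1)\simeq\sum_k\pi_k\Big(\sum_iq_{ik}-\frac12(m_k,\Gamma m_k)\Big).
\end{equation}

\emph{The second corrector.} When $j$ is closed, the terms $q_{ij}$, $q_{ji}$ and $(m_j,\Gamma m_j)$ disappear from $F_2$. This cancels \eqref{d1}. By \eqref{move} and \eqref{transport}, the other $M_{ik}$ change by
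$$u(P_1+P_2)+\bar uP_3+|u|^2(P_4+P_5)+u^2S_{ij}S_{jk}S_{kj}a_{ji}+\text{a cubic term},$$
where
\begin{gather*}
P_1=S_{ij}S_{jk}a_{ki},\qquad P_2=S_{ik}S_{kj}a_{ji},\qquad P_3=S_{ik}a_{kj}S_{ij}^*,\\
P_4=S_{ij}M_{jk}S_{ij}^*,\qquad P_5=S_{ik}S_{kj}\alpha_jS_{ij}^* .
\end{gather*}
The squared increments of $S_{ik}$ sum over $j$ to $\prec w$. Those of $a$ sum over all indices to $O(\cV)$. So in $\sum q_{ik}$ the terms of degree at least three in $u,\bar u$ are $\prec(w^{3/2}+w\theta)\cV$. The term $P_5$ contributes $\prec w\theta\cV$, because $\|S\pi\alpha S^*\|_{HS}\le\|\alpha\|_2$. We are left with
\begin{equation}\label{left}
\frac12\sum_{i,j,k}\pi_j\Big(\sum_{\nu=1}^3q(P_\nu,P_\nu)+2\Re q(P_1,P_2)+2\Re q(P_4,M_{ik})\Big).
\end{equation}

The entries of $S_{ij}\otimes\bar S_{ij}$ are those of $\Phi$, and $\|\Phi-W^0\|\le C\theta$. Replacing $\Phi$ by $W^0$ amounts to the rules
\begin{equation}\label{rule}
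S_{ij}PS_{ij}^*\to W^0_{ij}\tr P,\qquad|\tr{S_{ij}P}|^2\to\mathsf n^{-2}W^0_{ij}|P|^2 .
\end{equation}
In particular $q(S_{ij}P,S_{ij}P)\to(2-4/\mathsf n^2)W^0_{ij}|P|^2=\varkappa W^0_{ij}|P|^2$. This is where the symmetry class enters.

Each sum of $q(P_\nu,P_\nu)$ is the trace of a product of two kernels $\Phi$ and one kernel $a\otimes\bar a$. Replacing both kernels $\Phi$ costs
$$\prec\theta\,(w|U|)^{1/2}\max|a_{ij}|\,\|a\|_{HS}\prec\theta\sqrt w\,N^{-0.4}\,\cV\simeq0.$$
In each of the two cross terms we replace one kernel $\Phi$, at a cost $\prec\theta w\cV$. This gives
\begin{align*}
q(P_4,M_{ik})&\to-\tfrac12W^0_{ij}m_{jk}\bar m_{ik},\\
q(P_1,P_2)=-2\tr{a_{ki}^\sharp S_{kj}M_{ji}S_{kj}^*S_{ik}^*}&\to-\tfrac12W^0_{kj}m_{ji}\bar m_{ki}.
\end{align*}
Hence \eqref{left} is $\simeq\varkappa\mathcal I-\Re\sum_k(m_k,W^0\pi m_k)$, where
$$\mathcal I=\frac12\sum_{i,k}(W^0\pi W^0)_{ik}|a_{ik}|^2+\sum_{j,k}\pi_j(W^0W^0)_{jk}|a_{jk}|^2 .$$

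It remains to treat the change of $-\frac12\sum(m_k,\Gamma m_k)$. The term $P_4$ and the removal of $M_{jk}$ add up, over $j$, to $-L\pi M_{\cdot k}$. Since $(m_k,\Gamma m_k)\prec N^{-1}\sum_i|a_{ki}|^2$, replacing $L$ by $L^0$ costs $\prec\theta w\cV$. The result is $+\Re\sum_k(m_k,W^0\pi m_k)$, which cancels the cross terms. The term $P_5$ and the cubic term again contribute $\prec\theta w\cV$.

For the part quadratic in the increments, note that $\Gamma$ is a positive combination of kernels $\chi\otimes\bar\chi$, with $\chi$ a character, of total weight $\prec1/N$. By the expressions of the $P_\nu$, the increment of $\sum_i\chi_im_{ik}$ is bounded by a sum of terms of the form
$$|S_{jk}|\big(|(a\chi S)_{kj}|+|(a\chi S)_{jk}|+|(a\chi S)_{jj}||S_{jk}|+|a_{kj}|+|\alpha_j|\big)+|a_{kj}||(S^*\chi S)_{jk}| .$$
By \eqref{sizes} and unitarity, their squares sum over $j,k$ to $O(N^{-0.8}\cV)$. So this part is $\simeq0$, and
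\begin{equation}\label{d2}
\dd(\cE-F_1+F_2)\simeq\varkappa\,\mathcal I .
\end{equation}

\emph{The third corrector.} Closing $j$ adds $W^0_{ij}W^0_{jk}/(1-W^0_{jj})$ to $W^0_{ik}$. This contributes minus the first term of $\mathcal I$ to $\dd F_3$.

The mean change of $|a_{ik}|^2$ is $|S_{ij}a_{jk}|^2+|a_{ij}S_{kj}^*|^2$, plus terms containing $\alpha_j$, which contribute $\prec\theta\cV/N$. Together with the removal of $j$, this is the action of $-L\pi$ on each of the two indices. The columns of $\Gamma-W^0$ have energy $\prec1/N$, so replacing $L$ by $L^0$ costs $\prec\theta N^{-0.9}\cV$. As $L^0(\Gamma-W^0)=W^0W^0+O(N^{-30})$, we obtain minus the second term of $\mathcal I$. Products of the two changes are $\simeq0$, because $W^0_{ij}W^0_{jk}\prec N^{-2}$. Thus $\dd F_3\simeq-\mathcal I$, and \eqref{mart} follows from \eqref{d2}.

\subsection{Conclusion}
By \eqref{mart}, $\E\hat\cE/|\T|$ changes by $\prec N^{-0.3}$ during the whole closing. The moves of the candidates change it by less, since they concern a fraction $N^{C}\Lambda^{-2}$ of the torus.

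Define $\xi\cdot\hat\sigma_n\xi$ as the mean of $\hat\cE$ per point at level $n$, computed with the local matrices, with $\gamma$ in place of $\Gamma$, and with sums cut at distance $N^6$. By \eqref{sizes}, $\hat\sigma_n=\sigma_n+O(N^{1/5})$.

At the beginning of the step, $\Gamma$ is $c_0+\gamma$ at the relevant distances. At the end, in the new units, it is $c_0-\frac{\log\Lambda}{2\pi g_n}+\gamma$. By \eqref{sizes}, the errors in these asymptotics contribute $\simeq0$, and so does the change of $\sigma_n$ into $\sigma_{n+1}$ in $\gamma$ and $W^0$.

An additive constant in $\Gamma$ does not affect $F_1$, because $\sum\tr{\alpha_i}=0$. The same identity and stationarity show that $\tr{\alpha_i}$ is centered, so distant pairs do not contribute to $\E F_1$. The constant changes $F_2$ by $\simeq0$, because $\sum_im_{ik}=-2r_k\tr{\alpha_k}$. In $F_3$ it multiplies $\cE$. Therefore
$$\hat\sigma_n+\varkappa c_0\sigma_n=\hat\sigma_{n+1}+\varkappa\Big(c_0-\frac{\log\Lambda}{2\pi g_n}\Big)\sigma_{n+1}+O(N^{-1/4}).$$
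Since $c_0\prec1/N$ and $\sigma_{n+1}-\sigma_n=O(N^{0.55})$, Lemma~\ref{gain} follows.\qed

\section{The local density of states}\label{s5}
\subsection{Along the flow}
For $n\ge1$, let $Y_n$ be $-\Im G_{oo}$ for the potential $V^{(n)}$, computed in the square of radius $3R$ around $o$. Let $\cF_n$ be generated by the first $n$ steps. Let $\Omega_n$ be the event that, in each of these steps, the torus centered at $o$ has no bad point, no candidate is within distance $N^{10}$ of $o$, and the estimates of Sections~\ref{s1}--\ref{s4} and those below hold. Then $\mathbb P(\Omega_n\setminus\Omega_{n+1})\le N_n^{-10}$. So $\Omega=\bigcap\Omega_n$ has probability $1-o(1)$.

\begin{lemma}\label{ldos}
On $\Omega_1$, $Y_1=Y_*(1+o(1))$. For $n\ge1$, the variable $\zeta_n=(Y_{n+1}/Y_n-1)1_{\Omega_{n+1}}$ is $O(N^{-0.49})$. There are $\cF_n$-measurable $\chi_n=O(N^{-0.99})$ such that, on $\Omega_n$ and outside an event of probability $N^{-3}$,
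$$\E(\zeta_n|\cF_n)=O(N^{-2}),\qquad\E(\zeta_n^2+\chi_{n+1}-\chi_n|\cF_n)=\varkappa^2\frac{\log\Lambda}{2\pi g_n}+O(N^{-5/4}).$$
\end{lemma}

\begin{proof}
At step $0$ we close $o$ first. Like the move of a candidate, this preserves the hypotheses of Lemma~\ref{dilution}. By (M1) it gives $-\Im G_{oo}=Y_*(1+o(1))$.

Afterwards let $v_k=\sqrt{X_k}G_{ko}$, $\rho_k=v_k^*v_k$, and $d_k=v_k^\sharp v_k$, which is scalar. By the Ward identity, $\sum\rho_k$ is the scalar $Y=-\Im G_{oo}$. By \eqref{move}, closing $k$ gives
$$v_j'=v_j+uS_{jk}v_k,\qquad Y'=Y+2\Re(ud_k).$$
Normalize $Y=1$ at the beginning of a step, and assume $\|\rho\|_2^2\le N^{-1+\eps}$. At step $0$ this follows from (M1). The vector $v$ evolves like a column of $S$, so the proof of Lemma~\ref{dilution}(iii) applies to $\rho$ as long as $Y\le2$. Hence $\|\rho\|_2^2\prec N^{-1+\eps}$ throughout, and $Y-1\prec N^{-1/2+\eps}$ by Theorem~\ref{freedman}. Since $\rho(0)$ is negligible on $U'$, we have $\|\rho\|_2^2\prec1/N$ at the end. So the assumption is reproduced.

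For $n\ge1$, up to errors $O(N^{-1.3})$,
\begin{gather*}
\dd Y^2=2\sum_k\pi_k|d_k|^2,\qquad\dd\sum_k|d_k|^2=-\sum_k\pi_k|d_k|^2+\varkappa^2\mathcal J,\\
\dd\sum_{j,k}\Gamma_{jk}\tr{\rho_j^\sharp\rho_k}=-2\mathcal J,\qquad\text{where }\mathcal J=\sum_{j,k}W^0_{jk}\pi_k\tr{\rho_j^\sharp\rho_k}.
\end{gather*}
For the second formula, $d_j$ is a martingale with leading increment $2u\tr{v_j^\sharp S_{jk}v_k}$. We apply \eqref{rule}, with $4/\mathsf n^2=\varkappa^2$, at a cost $C\theta\|\rho\|_2^2$.

For the third formula, each entry of $\rho$ has drift $-L^0\pi\rho$, up to an error controlled by \eqref{close} that contributes $\prec\theta N^{-1/2}\|\rho\|_2$. Decomposing $\Gamma$ into characters, the part quadratic in the increments is $\prec N^{-1}\max|\rho_k|$.

Hence $Y^2+2\sum|d_k|^2+\varkappa^2\sum\Gamma_{jk}\tr{\rho_j^\sharp\rho_k}$ has drift $O(N^{-1.3})$. We conclude as in Section~\ref{s4}, with
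$$\chi_n=1_{\Omega_n}Y_n^{-2}\Big(2\sum_k|d_k|^2+\varkappa^2\sum_{j,k}\gamma(j-k)\tr{\rho_j^\sharp\rho_k}\Big).\qedhere$$
\end{proof}

The martingale $\sum(\chi_{n+1}-\E(\chi_{n+1}|\cF_n))$ has variance $o(1)$, and $\sum|\zeta_n|^3=o(1)$. By Theorem~\ref{thm3}, the conditional variances of $\zeta_1,\dots,\zeta_{n-1}$ therefore add up to $(1+o(1))\varkappa\log(\bar g_n/g_0)+o(1)$. If $N\to\infty$ and $\bar g_n/g_0\to1+\varkappa t>0$, the martingale central limit theorem, applied conditionally on $\cF_1$, gives
\begin{equation}\label{clt}
Y_n\longrightarrow Y_*e^{B(\tau)-\tau/2}\quad\text{in law}.
\end{equation}
If $\mathsf n=2$ and $N$ is fixed, the sum of the variances diverges. So, almost surely on $\Omega$,
\begin{equation}\label{slow}
Y_n\to0,\qquad Y_n\ge2^{-n}Y_1 .
\end{equation}

\subsection{Uniform absorption}
Let $Y_n(\eta)$ be $-\Im G_{oo}$ in infinite volume for the potential $V^{(n)}+\imath\eta$.

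\begin{lemma}\label{eta}
Let $\eta\le s_n^{-2}N^{-30}$. With probability $1-O(1/N)$, we have $|Y_n(\eta)-Y_n|\le\eta s_n^2N^{25}+e^{-N}$.
\end{lemma}
\begin{proof}
Let $\mathcal G(\cdot)$ be the resolvent of the square of radius $N^{10}$. Let $\nu\le Cs_n^2N^{21}$ be its number of orbitals, and $\eta_0=1/(N\nu)$. By the Ward identity and \eqref{apriori},
$$\E\|\eta_0\mathcal G(\eta_0)\|_{HS}^2\le C/N,\qquad\E\,\eta_0\|\mathcal G(\eta_0)\delta_o\|^2\le C.$$
So, with the stated probability, $\|\mathcal G(0)\|\le1/\eta_0$ and $\|\mathcal G(0)\delta_o\|^2\le N/\eta_0$, and all points of the square are good. Expand $\mathcal G(\eta)\delta_o$ in powers of $\eta$. Its value at $o$ differs from that at $\eta=0$ by at most $CN\eta/\eta_0$. At the boundary, the first $N^4$ terms are at most $e^{-N^3/3}$ by (G0), and the remainder is smaller. The resolvent identity and \eqref{apriori} give the passage to infinite volume.
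\end{proof}

For $y>0$, the function $e^{-yY}=|e^{-\imath yG_{oo}}|$ is the modulus of a bounded holomorphic function. Hence
\begin{equation}\label{lower}
\E\,e^{-yY(\eta)}\ge\E\,e^{-yY_n(\eta)}.
\end{equation}

For the converse, let $\mathcal P_n$ be the set of orbitals that could be open at level $n$, given the cosets. It is stationary, independent of the final potential $V$, and has at most $s_n^{-2+2/K}$ orbitals per vertex. Let $\tilde G(\eta)$ and $\tilde Y_n(\eta)$ be obtained by replacing $V$ with $\imath\lambda$ on $\mathcal P_n$. Then $e^{-\imath y\tilde G_{oo}}$ is the conditional expectation of $e^{-\imath yG_{oo}}$ given $\mathcal P_n$ and the potential outside $\mathcal P_n$. These data are $\cF_n$-measurable, so
\begin{equation}\label{upper}
\E\,e^{-y\tilde Y_n(\eta)}\le\E\,e^{-yY_n(\eta)}.
\end{equation}
On $\mathcal P_n$, let $v=\sqrt\lambda\,\tilde G\delta_o$ and $S=1-2\imath\lambda\tilde G$, which is a contraction. By \eqref{wave},
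\begin{equation}\label{diff}
G_{oo}-\tilde G_{oo}=-2\imath\sum_kv_k^\sharp z_kb_k,\qquad(1-SZ)b=v.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Choose $n$ with $\log s_n\sim2\pi g_0t'$, where $t'<t$ and $1+\varkappa t'>0$. By \eqref{lower}, Lemma~\ref{eta} and \eqref{clt}, the lower limit of $\E e^{-yY(\eta)}$ is at least the Laplace transform of the claimed law at $t'$. We let $t'$ increase. If $1+\varkappa t\le0$, this proves that $Y(\eta)\to0$.

Otherwise take $t'$ slightly larger than $t$, and $K$ so large that $s_n^{-2+2/K}\le e^{-cN}\eta$. We have $\sum_j|\tilde G_{kj}|^2\le1/(\lambda\eta)$ for $k\in\mathcal P_n$. So stationarity gives $\E\|v\|^2\le CNe^{-cN}$. Averaging \eqref{diff} over a common rotation of the $z_k$, as for \eqref{apriori}, gives $\E|G_{oo}-\tilde G_{oo}|^{1/2}\le C\E\|v\|\to0$.

Now let $\eta'=e^{-N^3}$. Outside $\mathcal P_n$, replace $\imath(\eta-\eta')$ by independent Cauchy variables of scale $\eta-\eta'$. This increases $\E e^{-y\tilde Y_n}$, and produces the variable $\tilde Y_n(\eta')$ of the model with disorder $\lambda+\eta-\eta'$. That model is mixing with the same $\mathsf m$ and $J$. Applying \eqref{upper}, Lemma~\ref{eta} and \eqref{clt} to it gives the matching upper limit, as $t'$ decreases to $t$. The moments converge because $\E Y(\eta)\le1/\lambda$.
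\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose $\xi\le e^{2\pi g_0t'}$ along a subsequence, with $t'<t<\frac12$, and let $\eta=e^{-4\pi g_0t}$. By the resolvent identity, $G_{oo}(\eta)$ is then $o(1)$-close to its value in the box of radius $N^2e^{2\pi g_0t'}$. The number of orbitals of this box is exponentially smaller than $1/\eta$. By the proof of Lemma~\ref{eta}, this value is close to the one at $\eta=0$, which is real. So $Y(\eta)\to0$, which contradicts Theorem~\ref{thm1}.
\end{proof}

\subsection{Singular continuous spectrum}
We have $G_{ii}=(V_i+\Sigma_i)^{-1}$ with $\Sigma_i$ scalar and independent of $V_i$. Hence rank one perturbation theory applies, and gives the following.

\begin{theoA}[\cite{SW}]\label{sw}
Suppose that, for almost every $E\in I$, almost surely $\Im G_{ii}(0+)=0$ and $\sup_\eta\|G(\eta)\delta_i\|=\infty$. Then the spectral measure at $i$ is almost surely singular continuous in $I$.
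\end{theoA}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Fix $N$ so large that $\mathbb P(\Omega)\ge\frac12$. Fix $E$ at which all entries of $G$ almost surely have boundary values; this holds for almost every $E$. In \eqref{lower}, let $\eta\to0$, then $n\to\infty$, then $y\to\infty$. By Lemma~\ref{eta} and \eqref{slow}, we get $Y(0+)=0$ with probability at least $\frac12$.

Next, take $y=3^n$ and $\eta=e^{-N_n^2}$ in \eqref{upper}. By \eqref{slow}, $\tilde Y_n(\eta)\ge4^{-n}$ with probability at least $\frac14$ for large $n$. On the other hand, \eqref{diff} gives $\tilde Y_n(\eta)\le Y(\eta)+C\|b\|^2$. With $\psi=G(\eta)\delta_o$, we have $Y(\eta)=\eta\|\psi\|^2$, and $|b_k|\le C(|\psi_k|+|(H\psi)_k|)$ for $k\ne o$. Suppose $\sup_\eta\|\psi\|<\infty$ almost surely. Averaging over $\mathcal P_n$, which is independent of $V$, would then give $4^n\tilde Y_n(\eta)\to0$ in probability. So the supremum is infinite with positive probability.

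It remains to prove a zero-one law, in the spirit of \cite{JL}. The entry $G_{ji}(0+)$ is almost surely invertible. Indeed, its determinant is a rational function of the potential in a large box. Sending the potential to infinity outside a shortest path from $i$ to $j$ shows that this function is not zero.

Changing $V_j$ adds to $G\delta_i$ a nonzero multiple of $G\delta_j\,G_{ji}$. So if $\|G(\eta)\delta_i\|$ is bounded for two values of $V_j$, then so is $\|G(\eta)\delta_j\|$. The same holds for the property $\eta\|G(\eta)\delta_i\|^2\to0$. Both properties are therefore almost surely independent of $i$, and have probability $0$ or $1$ by ergodicity. Theorem~\ref{sw} concludes the proof.
\end{proof}

\section{Discussion}\label{s6}
Theorem~\ref{thm1} computes the Anderson side of the comparison conjectured in \cite{Sabot}, for our hoppings. It does not prove or disprove that conjecture. The following remark is only heuristic. The $\mathbb H^{2|2}$ model with conductances $rW$ of \cite{Sabot} has stiffness $rg_0/2$, and perturbation theory lowers this stiffness by $\frac1{2\pi}\log s$. It would vanish at $s=e^{\pi rg_0}$. This agrees with Theorem~\ref{thm1} exactly when $r=1$, the upper endpoint in the conjecture.

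Two limitations should be stated. First, the one-orbital model at weak disorder is not covered. There the normalized conductances between nearby vertices are not small, so the first step would need a separate argument. Second, for real hopping we determine the scale at which $Y$ degenerates from both sides, but we bound the decay length of the Green function only from below. An upper bound $\xi\le e^{(\pi+o(1))g_0}$ would require following the flow to conductivities of order one.

\appendix
\section{Closing a bad region: proof of Lemma~\ref{heal}}\label{appA}
If there are bad points, let $D$ be a square of side $100R$, made of cells, with the bad points in its middle third. We know nothing about its rows. We move its orbitals in small steps, and between two steps we close layers of good orbitals around it, which erases the damage.

Let $A_m$ be the complement of the $3Rm$-neighborhood of $D$. There are $(\log N)^7$ rounds. In round $j\ge0$, we first choose a uniform orbital of $D$, $|D|$ times, and move it with $|z|=\varrho=(\log N)^{-2}$. We then close the three layers $A_m\setminus A_{m+1}$, $m=3j,3j+1,3j+2$, one after the other. After the last round we close $D$. This closes a square $Q_0$, with the correct law. If there is no bad point, nothing is done.

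\emph{Unchanged rows.} Consider a row at distance at least $2R$ from all orbitals moved so far in this procedure. Its restriction to the other orbitals is a martingale in the unit ball, with initial norm at least $1-e^{-N^3/3}$. So w.o.p.\ it changes by at most $e^{-N}$. This gives (a). It also shows that the rows in $A_{m+1}$ are still unchanged when we begin layer $m$.

By (G1) and (G2), or by (M1), unchanged rows have off-diagonal entries $W_{ij}\le w_*=CN^{-1+2\eps}$ and form a smoothing set. The moves of the candidates preserve these properties. Indeed, they multiply isolated rows by bounded factors and otherwise change $\Phi^\circ$ by $O(w_*)$ in norm.

\emph{Coercivity.} Let $A$ be one of the $A_m$, or the whole torus. Let $S^\circ$ be the matrix $S$ before any move, restricted to $A\times A$ and to distances at most $\ell N^{2\eps}$. By (G2) and (G3), or by (M2) and (M3), the form $\frac12\|[S^\circ,f]\|_{HS}^2$ is within $N^{-1/5}$ in norm of the form obtained by replacing $\Phi$ with the reference kernel. The latter is comparable to $\cD_A$, and so is the former by Lemma~\ref{local}.

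Now follow the form
$$\mathcal B(f)=\tfrac12\Re([S^\circ,f],[S,f])_{HS}.$$
Here we omit the scalar factors on the rows of the candidates, which change $\|[S,f]\|_{HS}$ by a bounded ratio. Suppose that the rows in $A$ have off-diagonal entries $W_{ij}\prec w$. A move at $k$ adds to $\mathcal B$ two centered terms:
\begin{itemize}
\item a diagonal form, with entries at most $C|S_{ik}||(S^{\circ*}S_{\cdot k})_i|$;
\item a form bounded by $C\sum_iW_{ik}|f_i|^2$.
\end{itemize}
Both have norm $\prec\sqrt w$, and their squares sum over $k$ to $\prec w$. By Theorem~\ref{freedman}, $\mathcal B$ changes by $\prec\sqrt w$ in norm. The same bound holds for the moves of the candidates, which are far apart.

The form $\mathcal B$ keeps the range of $S^\circ$ and vanishes on constants. So Lemma~\ref{local} gives $\mathcal B(f)\ge\frac14\|[S^\circ,f]\|^2_{HS}$. By Cauchy--Schwarz, $(f,Lf)\ge c\,\cD_A(f)$. This gives (c), and also \eqref{nash} at the beginning of each layer.

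\emph{Entries.} We show by induction that $W_{ik}\le w$ for all $i\in A_{3j}$ at the beginning of round $j$. The diagonal entries are included, as $n\ge1$ here.

During the small moves, each orbital of $D$ is chosen at most $(\log N)^2$ times w.o.p., so its row is rescaled by a bounded factor. Apart from this factor, $S_{ik}$ is a martingale with increments $O(\varrho\sqrt w)$ and variance $O(\varrho^2w)$, as long as the entries are $O(w)$. By Theorem~\ref{freedman} they remain $O(w)$. We then apply Lemma~\ref{dilution} to the three layers.
\begin{itemize}
\item After the first layer, the entries are $\prec w$ by (i), and $A_{3j+1}$ is smoothing by (ii).
\item After the second layer, $\|\rho^i1_{A_{3j+2}}\|_2^2\prec w_*$ for every open $i$, including those in $D$. This follows from (iii), because the rows in $A_{3j+2}$ were unchanged before this layer.
\item After the third layer, $W_{ik}\prec w_*\ll w$ for $i\in A_{3j+3}$, again by (iii).
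\end{itemize}
This closes the induction and gives (b), up to the closing of $D$.

\emph{Closing $D$.} Let $z_k$ be the total move of $k\in D$. Its law is rotation invariant. Each small move multiplies $\E(1-|z_k|^2)^{1/2}$ by at most $1-c\varrho^2$. So w.o.p.\ $1-|z_k|^2\le\beta=e^{-(\log N)^2}$ for all $k\in D$.

Let $A$ be the complement of $Q_0$, and let $S$ be the matrix with the layers closed and $D$ unmoved. The total conductance between $D$ and $A$ is then at most $\beta\|(1-S_{DD}Z)^{-1}S_{DA}\|_{HS}^2$. Averaged over a common rotation of $Z$, this equals
$$\beta\sum_{m\ge0}\|(S_{DD}Z)^mS_{DA}\|_{HS}^2\le\beta|D|,$$
since the sum telescopes by unitarity. By the martingale argument used for unchanged rows, closing $D$ changes $S_{AA}$ negligibly.\qed

\section{An explicit mixing hopping}\label{appB}
Let $N$ be a power of $4$. Pair the orbitals of each vertex. The combinations $(e\pm e')/\sqrt2$ of paired orbitals form two groups of $N/2$ channels. Color the faces of $\Z^2$ as a chessboard, and let each vertex give one group to each of its two black faces. A black face then has $N$ channels from its even corners and $N$ from its odd corners. On these channels let
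$$H=\begin{pmatrix}0&F\\F^*&0\end{pmatrix},$$
where $F$ is unitary with all entries of modulus $N^{-1/2}$. For $\mathsf n=1$, take a normalized Hadamard matrix. For $\mathsf n=2$, with quaternion units $\mathbf i,\mathbf j$ and indices in $(\Z/\sqrt N\Z)^2$, take
$$F_{(a,b),(a',b')}=N^{-1/2}\,e^{2\pi\mathbf i\,aa'/\sqrt N}\,e^{2\pi\mathbf j\,bb'/\sqrt N}.$$

Then $H^2=1$, and $H_{ij}H_{ij}^*=1/(4N)$ for all orbitals of neighboring vertices. With $\zeta=E-\imath\lambda$, we have $G^0=(H+\zeta)/(1-\zeta^2)$. So (M1), (M2) and the scalar part of (M3) hold, with $J=\frac14|1-\zeta^2|^{-2}$ on the four unit vectors, and
$$\mathsf m=\frac{\zeta}{1-\zeta^2},\qquad g_0=\frac{\lambda^2N}{|1-\zeta^2|^2}.$$

On traceless matrices, conjugation by $e^{\mathbf i\vartheta}$ is the rotation of angle $2\vartheta$ about the axis $\mathbf i$. The matrix $(N^{-1/2}e^{4\pi\imath aa'/\sqrt N})_{a,a'}$ has norm $\sqrt2N^{-1/4}$. Hence the kernel of conjugation by the entries of $F$ is a product of two contractions. Up to $O(N^{-1/4})$, one projects on the axis $\mathbf i$ and the other on the axis $\mathbf j$. Their product has norm $O(N^{-1/4})$, which proves (M3).

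{\footnotesize
\begin{thebibliography}{99}
\bibitem{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan. Scaling theory of localization: absence of quantum diffusion in two dimensions. \emph{Phys. Rev. Lett.} 42, 1979.
\bibitem{Chen} T. Chen. Localization lengths and Boltzmann limit for the Anderson model at small disorders in dimension 3. \emph{J. Stat. Phys.} 120, 2005.
\bibitem{vDK} H. von Dreifus and A. Klein. A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124, 1989.
\bibitem{DYYY} S. Dubova, K. Yang, H.-T. Yau and J. Yin. Delocalization of two-dimensional random band matrices. Preprint, 2025.
\bibitem{GLK} L. P. Gor'kov, A. I. Larkin and D. E. Khmel'nitskii. Particle conductivity in a two-dimensional random potential. \emph{JETP Lett.} 30, 1979.
\bibitem{HLN} S. Hikami, A. I. Larkin and Y. Nagaoka. Spin-orbit interaction and magnetoresistance in the two dimensional random system. \emph{Prog. Theor. Phys.} 63, 1980.
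\bibitem{JL} V. Jak\v si\'c and Y. Last. Spectral structure of Anderson type Hamiltonians. \emph{Invent. Math.} 141, 2000.
\bibitem{KS} R. Kyng and S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. \emph{FOCS}, 2016.
\bibitem{LY} X. Lai and F. Yang. Localization lengths for two-dimensional random band matrices: exponential lower bounds. arXiv:2609.24426.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random walk: a modern introduction}. Cambridge University Press, 2010.
\bibitem{Lerner} I. V. Lerner. Distribution functions of current density and local density of states in disordered quantum conductors. \emph{Phys. Lett. A} 133, 1988.
\bibitem{OAI1} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, 2026.
\bibitem{OAI2} OpenAI. Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, 2026.
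\bibitem{Sabot} C. Sabot. The $\mathbb H^{2|2}$-model and the Anderson model with Cauchy potential: similarities and a conjectured relation. arXiv:2611.27863.
\bibitem{SSW} W. Schlag, C. Shubin and T. Wolff. Frequency concentration and localization lengths for the Anderson model at small disorders. \emph{J. Anal. Math.} 88, 2002.
\bibitem{SW} B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.} 39, 1986.
\bibitem{Tropp} J. A. Tropp. Freedman's inequality for matrix martingales. \emph{Electron. Commun. Probab.} 16, 2011.
\end{thebibliography}}
\end{document}
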